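\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\ggo}{\mathfrak g}\newcommand{\kg}{\mathfrak k}\newcommand{\ngo}{\mathfrak n}
\newcommand{\zg}{\mathfrak z}\newcommand{\tg}{\mathfrak t}\newcommand{\rg}{\mathfrak r}
\newcommand{\ig}{\mathfrak i}\newcommand{\ag}{\mathfrak a}\newcommand{\bg}{\mathfrak b}
\newcommand{\sca}{\mathcal S}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\unm}{\tfrac12}\newcommand{\unc}{\tfrac14}\newcommand{\lb}{[\cdot,\cdot]}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
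\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Pluriclosed flow on contractible Lie groups]{On the convergence of the pluriclosed flow to solitons on contractible Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of the pluriclosed flow of left-invariant metrics on every Lie group diffeomorphic to a euclidean space, in particular on every simply connected solvable Lie group. The rescaled solution $\omega(t)/t$ converges in the Cheeger-Gromov sense to an expanding pluriclosed soliton, with no need to pass to a subsequence. The limit depends only on the Aeppli class of the initial metric, and each eigenvalue of $\omega(t)$ is comparable to $t$, $\sqrt t$ or $1$. As applications, we obtain a structure theorem for pluriclosed solvable Lie groups and an existence criterion for solitons on exponential groups.
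\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

A hermitian metric $\omega$ on a complex manifold $(M,J)$ is called {\it pluriclosed} (or SKT) if $\partial\db\omega=0$. The {\it pluriclosed flow} (PCF) of Streets and Tian \cite{ST1,ST2} deforms such metrics by
\begin{equation}\label{PCF}
\tfrac{\partial}{\partial t}\omega=-\rho^{1,1},
\end{equation}
where $\rho$ is the Ricci form of the Bismut connection. We consider left-invariant solutions on a Lie group $G$, for which \eqref{PCF} is an ODE on the Lie algebra $\ggo$. These descend to the quotients of $G$ by lattices, such as nilmanifolds, Inoue surfaces, Oeljeklaus-Toma manifolds and non-K\"ahler properly elliptic surfaces, and they are the models for collapsing along the flow. A left-invariant pluriclosed metric $\omega$ will be called an {\it expanding soliton} if $t\varphi_t^*\omega$ solves \eqref{PCF} for some holomorphic automorphisms $\varphi_t$ of the group, with $\varphi_1$ the identity.

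Blow-downs of immortal homogeneous Ricci flows subconverge to expanding solitons, by a theorem of B\"ohm and Lafuente \cite{BL1} which followed Lott's work in low dimensions \cite{Lott}, and the limit is unique on solvable groups of real type \cite{BL2}. The corresponding problem for PCF has remained open, even for solvable groups:

\begin{quote}
Does $\omega(t)/t$ approach a soliton as $t\to\infty$, and is this soliton independent of the sequence of times?
\end{quote}

Convergence is meant in the {\it pointed} (or Cheeger-Gromov) sense, for both the metric and the complex structure. Positive answers were obtained from the explicit form of the ODE by Boling \cite{Bol} for compact complex surfaces, by Arroyo and Lafuente \cite{AL} for $2$-step nilpotent and almost-abelian groups (see also \cite{EFV2}) and by Fusi and Vezzoni \cite{FuV} for Oeljeklaus-Toma manifolds. The most general results are due to Fusi, Lafuente and Stanfield. They proved that solutions on solvable groups are immortal \cite{FLS1} and, recently, that they subconverge to solitons if the Killing form of $\ggo$ is positive semi-definite \cite{FLS2}. We refer to \cite{FV,Kw} for the flow in the presence of a balanced metric and to \cite{FSV} for long-time existence with non-invariant initial data.

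We answer both questions affirmatively for every Lie group diffeomorphic to $\RR^{2n}$. These are the simply connected groups whose Levi factor is a product of copies of $\widetilde{\mathrm{SL}}_2(\RR)$, so all simply connected solvable groups are included. More precisely, we prove the following for any left-invariant PCF-solution on such a group $(G,J)$ (see Theorem \ref{main}).

\begin{itemize}
\item The solution is immortal and its curvature is $O(1/t)$.
\item There is a decomposition $\ggo=\ggo_0\oplus\ggo_1\oplus\ggo_2$, the same for all solutions, such that $|X|^2_{g(t)}$ is uniformly comparable to $t|X_0|^2+\sqrt t\,|X_1|^2+|X_2|^2$.
\item As $t\to\infty$, the whole family $(G,J,\omega(t)/t)$ converges in the pointed sense to an expanding soliton $(G_\infty,J,\omega_\infty)$. The pair $(G_\infty,J)$ is determined by $(G,J)$, and $\omega_\infty$ by the invariant Aeppli class of the initial metric.
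\end{itemize}

Some topological hypothesis is necessary: the standard metric on $\mathrm{SU}(2)\times\RR$ is a fixed point, and its blow-down collapses.

Our starting point is the approach of Lauret and Rodr\'\i guez Valencia \cite{LR} to the Chern-Ricci flow. They use that the Chern-Ricci form of a Lie group does not depend on the metric. The solution is then linear in time, the Lie algebra splits into growing and static directions, and the limit soliton is read off from the resulting contraction of the Lie bracket. PCF cannot be integrated in this way, but $\rho$ is still the sum of a metric-independent term, which for unimodular groups is the Chern-Ricci form, and a term given by a single vector (Section \ref{bismut}). We show in Section \ref{flow} that, as a consequence, any solution behaves up to constants like a linear one: $\omega(t)$ is almost increasing and $\omega(t)/t$ is almost decreasing. We also prove there that the flow does not increase a natural distance between potentials. This replaces the explicit formula for the solution, and it is the source of uniqueness.

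In Section \ref{slow} we study the directions of sublinear growth, which play the role of the kernel of the Chern-Ricci operator in \cite{LR}. They need not form an ideal, but they do after a change of the transitive group. The main theorem is proved in Section \ref{conv}, and Section \ref{solv} contains applications to solvable groups and examples.

\section{Bismut-Ricci form}\label{bismut}

Let $(M,J,g)$ be a hermitian manifold of real dimension $2n$, with $\omega=g(J\cdot,\cdot)$, Levi-Civita connection $D$ and scalar curvature $R$. We denote by $\{e_i\}$ an orthonormal frame, and norms of tensors are obtained by summing over all indices. For a $2$-form $\beta$ we set
$$
\beta^J=\beta(J\cdot,J\cdot),\qquad \beta^{1,1}=\unm(\beta+\beta^J),\qquad \tr_\omega\beta=\unm\sum\beta(e_i,Je_i).
$$
The Lee form is $\theta(X)=\tr_\omega\iota_Xd\omega$ and the torsion is $H=d\omega(J\cdot,J\cdot,J\cdot)$. The metric is pluriclosed if and only if $dH=0$. Consider the connections
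$$
g(\nabla^\pm_XY,Z)=g(D_XY,Z)\pm\unm H(X,Y,Z).
$$
The {\it Bismut connection} is $\nabla^+$. It satisfies $\nabla^+J=0$, and its Ricci form is
$$
\rho(X,Y)=\unm\tr J\big([\nabla^+_X,\nabla^+_Y]-\nabla^+_{[X,Y]}\big).
$$
For pluriclosed metrics one has (see \cite{IP,ST2})
\begin{equation}\label{rhoric}
\rho(X,JX)=\Ric(X,X)-\unc H^2(X,X)+(D_X\theta)(X),
\end{equation}
where $H^2(X,X)=|\iota_XH|^2$.

From now on all structures are left-invariant on a Lie group with Lie algebra $\ggo$. We define $\tau,\kappa\in\ggo^*$ and $\zeta\in\ggo$ by
$$
\tau(X)=\tr\ad X,\qquad \kappa(X)=\unm\tr(J\ad X)+\unm\tau(JX),\qquad \zeta=-\unm\sum[e_i,Je_i].
$$
Only $\zeta$ depends on the metric. For $\xi\in\ggo^*$ we write $L\xi=(d\xi)^{1,1}$, so that
\begin{equation}\label{trL}
\partial\db L\xi=0,\qquad \tr_\omega L\xi=\xi(\zeta).
\end{equation}
Two pluriclosed metrics are in the same (invariant) {\it Aeppli class} if their difference lies in $L\ggo^*$. The formula for $\rho$ below is due to Vezzoni \cite{Vz}; we prove it in order to fix the signs.

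\begin{lemma}\label{rho}
$\rho=d\kappa-d\zeta^\flat$ and $\theta=(J\zeta)^\flat-\tau$.
\end{lemma}

\begin{proof}
For $v\in\ggo$ we regard $Dv$ and $\nabla^\pm v$ as endomorphisms of $\ggo$. Then $\tr\nabla^+v=\tr Dv=-\tau(v)$ and $\tr(JDv)=-g(\zeta,v)$. The trace of $J\nabla^+v=\nabla^+(Jv)$ is therefore $-\tau(Jv)$. By the definition of $\nabla^+$ it also equals $-g(\zeta,v)+\theta(Jv)$, which gives $\theta$. Next, $\nabla^+_v=\ad v+\nabla^-v$ and $\nabla^-v=2Dv-\nabla^+v$, so
$$
\unm\tr(J\nabla_v^+)=\kappa(v)-g(\zeta,v).
$$
Since $\rho(X,Y)=-\unm\tr(J\nabla^+_{[X,Y]})$, the lemma follows.
\end{proof}

\begin{lemma}\label{bochner}
Let $\omega$ be pluriclosed. For $v\in\ggo$ and $\xi=v^\flat$,
$$
\rho(v,Jv)+2L\xi(\zeta,Jv)-|L\xi|^2=-|\nabla^-v|^2.
$$
\end{lemma}

\begin{proof}
Let $\Sigma$ be the symmetric part of $D\xi$, so that $D\xi=\Sigma+\unm d\xi$ and $\nabla^-\xi=\Sigma+\unm(d\xi+\iota_vH)$. As $v$ has constant length and constant divergence, we have $(D_vv)^\flat=\iota_vd\xi$ and
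$$
\Ric(v,v)=\operatorname{div}(D_vv)-\tr(Dv)^2=-\tau(D_vv)-|\Sigma|^2+\unc|d\xi|^2.
$$
By Lemma \ref{rho}, $(D_v\theta)(v)=-\theta(D_vv)=\tau(D_vv)-d\xi(v,J\zeta)$. Thus \eqref{rhoric} becomes
\begin{equation}\label{b1}
\rho(v,Jv)=-|\nabla^-v|^2+\unm|d\xi|^2+\unm\la d\xi,\iota_vH\ra-d\xi(v,J\zeta).
\end{equation}
The definition of $H$ gives
$$
H(v,X,Y)=d\xi(JX,JY)-g([Jv,JX],Y)+g([Jv,JY],X).
$$
On the other hand, evaluating $d(d\xi)=0$ on $(Jv,e_i,Je_i)$ and summing over $i$, we get $\sum d\xi(e_i,[Jv,Je_i])=d\xi(\zeta,Jv)$. Hence
$$
\la d\xi,\iota_vH\ra=\la d\xi,(d\xi)^J\ra-2d\xi(\zeta,Jv).
$$
It remains to insert this in \eqref{b1} and use that $2|L\xi|^2=|d\xi|^2+\la d\xi,(d\xi)^J\ra$ and $2L\xi(\zeta,Jv)=d\xi(\zeta,Jv)+d\xi(v,J\zeta)$.
\end{proof}

\section{Pluriclosed flow}\label{flow}

Unless otherwise stated, solutions start at $t=1$. We write $\zeta_t$ and $|\cdot|_t$ for the vector $\zeta$ and the norm of $g(t)$. The letter $C$ stands for positive constants independent of time, and $C_n$ for constants depending only on $n$. By Lemma \ref{rho}, the solution is $\omega(t)=\omega(1)+L\alpha(t)$, where the {\it potential} $\alpha(t)\in\ggo^*$ solves the autonomous ODE
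\begin{equation}\label{ode}
\tfrac{d}{dt}\alpha=\zeta^\flat-\kappa,\qquad\alpha(1)=0.
\end{equation}
The reduction of PCF to a flow of $1$-forms, and the use of Bochner formulas for it, go back to \cite{ST2,S2}. In our setting they take the following form, valid on any Lie group.

\begin{proposition}\label{contr}
If $\xi(t)$ solves the linearization of the differential equation in \eqref{ode} along a solution, then $\frac{d}{dt}|\xi|_t^2=-|\nabla^-\xi|_t^2\leq0$.
\end{proposition}

\begin{proof}
The variation of $\omega$ is $L\xi$, and that of $\tr_\omega\beta$, for a fixed $2$-form $\beta$, is $-\unm\la L\xi,\beta\ra$. So if $v$ is the vector dual to $\xi$, then $\dot\xi(v)=L\xi(\zeta,Jv)-\unm|L\xi|^2$ by \eqref{trL}. Since $\frac{d}{dt}|\xi|^2=\rho(v,Jv)+2\dot\xi(v)$, Lemma \ref{bochner} applies.
\end{proof}

\subsection*{Contractible groups}
In the rest of the paper $G$ is diffeomorphic to $\RR^{2n}$. Let $\rg$ and $\ngo$ be the radical and the nilradical of $\ggo$, and fix a maximal chain of ideals $\ggo=\ig_1\supset\dots\supset\ig_{m+1}=0$ passing through $\rg$. Each factor $V_k=\ig_k/\ig_{k+1}$ is either isomorphic to $\mathfrak{sl}_2(\RR)$ or abelian, and the simple factors come first. Let $\pi_k$ be the representation of $\ggo$ on $V_k$. It vanishes on $\ngo$ and on $\ig_{k+1}$, and also on $\ig_k$ if $V_k$ is abelian.

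Given a metric, we identify $V_k$ with the orthogonal complement of $\ig_{k+1}$ in $\ig_k$. We denote by $X^k$ the $V_k$-component of $X$ and put $X^{<k}=\sum_{j<k}X^j$. Then
\begin{equation}\label{bracket}
[X,Y]^k=\pi_k(X^{<k})Y^k-\pi_k(Y^{<k})X^k+[X^k,Y^k]^k+\nu(X,Y)^k,
\end{equation}
where $\nu(X,Y)^k:=[X^{<k},Y^{<k}]^k$. The scalar curvature of a left-invariant metric is $-\unc\sum|[e_i,e_j]|^2-\unm\sum\tr(\ad e_i)^2-|\tau|^2$ (see \cite[7.39]{Bes}). We take a basis adapted to the $V_k$ and use the identity
\begin{equation}\label{sym}
|E|^2+\tr E^2=2|\Sym E|^2
\end{equation}
for the symmetric part of an endomorphism. This gives
\begin{equation}\label{scal}
R=\sum_kR_k-\sum_{j<k}\sum_{e_i\in V_j}|\Sym\pi_k(e_i)|^2-\unc|\nu|^2-|\tau|^2,
\end{equation}
where $R_k$ is the scalar curvature of the metric Lie algebra $V_k$. A simple $V_k$ has an orthogonal basis with
\begin{equation}\label{milnor}
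[u_1,u_2]=-u_3,\qquad[u_2,u_3]=u_1,\qquad[u_3,u_1]=u_2
\end{equation}
(see \cite{Mil}), and if $a,b,c$ are the squared lengths of $u_1,u_2,u_3$, then
\begin{equation}\label{Rk}
-R_k=\frac1a+\frac1b+\frac{(a-b)^2+c^2}{2abc}.
\end{equation}
All the terms in \eqref{scal} are therefore nonpositive. The resulting inequality $R\leq0$ is classical \cite{BB}.

Up to diffeomorphisms and a factor $2$ in time, $(g(t),H(t))$ is a generalized Ricci flow \cite{ST2}. The function $\sca=R-\frac1{12}|H|^2$ is constant in space, so its evolution equation (see \cite{S3}) yields
\begin{equation}\label{Sdot}
\tfrac{d}{dt}\sca\geq|\Ric-\unc H^2|^2.
\end{equation}
This monotonicity is also the tool behind the long-time existence theorem in \cite{FLS1}.

\begin{lemma}\label{decay}
Any left-invariant pluriclosed metric on $G$ satisfies $\sca\leq0$, $|\Sym\pi_k(X^{<k})|^2\leq|\sca||X|^2$ and
$$
|H|^2+|\nu|^2+\textstyle\sum|R_k|+|\zeta|^2+|\kappa(\zeta)|\leq C_n|\sca|.
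$$
Along a solution defined on $[s,t]$, one has $|\sca(t)|\leq\min\{|\sca(s)|,2n/(t-s)\}$.
\end{lemma}

\begin{proof}
By \eqref{scal}, $|\sca|$ controls $|H|^2$ and each term of $R$. Lemma \ref{rho} gives $|\zeta|\leq C_n(|H|+|\tau|)$, and the trace of \eqref{rhoric} reads
$$
2\kappa(\zeta)-2|\zeta|^2=R-\unc|H|^2-\la\tau,\theta\ra.
$$
This proves the first assertion. By \eqref{Sdot}, $\frac{d}{dt}\sca\geq\frac1{2n}(R-\unc|H|^2)^2\geq\frac1{2n}\sca^2$, which implies the second.
\end{proof}

In particular $|\sca(t)|\leq C/t$ for $t\geq1$. The next proof is where we use that $\kappa$ is the same for all metrics.

\begin{proposition}\label{mono}
Every solution is defined on $[1,\infty)$ and satisfies
\begin{equation}\label{almost}
C^{-1}g(s)\leq g(t)\leq C\,\tfrac ts\,g(s),\qquad 1\leq s\leq t.
\end{equation}
Any two solutions on $(G,J)$ are uniformly equivalent on $[1,\infty)$.
\end{proposition}

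\begin{proof}
Let $\omega,\hat\omega$ be solutions, fix a time $a$ at which $\omega$ is defined, and put $f(r)=\tr_{\omega(a)}\hat\omega(r)$. By \eqref{trL} and \eqref{ode},
$$
f'(r)=\hat g(r)(\hat\zeta_r,\zeta_a)-\kappa(\zeta_a).
$$
The last term only involves $g(a)$. Since $\hat g(r)\leq f(r)g(a)$, Lemma \ref{decay} gives $|f'|\leq C\sqrt{f/(ar)}+C/a$. Thus $F=\sqrt{f+r/a}$ satisfies $|F'|\leq C/\sqrt{ar}$, and so
\begin{equation}\label{lip}
|F(r)-F(r')|\leq C\,|\sqrt r-\sqrt{r'}|/\sqrt a.
\end{equation}
For $\hat\omega=\omega$ and $r'=a$ we obtain $\tr_{\omega(a)}\omega(r)\leq C\max\{1,r/a\}$. This is \eqref{almost}, and it keeps $g(t)$ in a compact set of metrics on bounded time intervals. For arbitrary $\hat\omega$, the lower bound in \eqref{almost} shows that $f(1)\leq C$, and then $f(a)\leq C$ by \eqref{lip}.
\end{proof}

\begin{proposition}\label{stab}
Let $\omega^0,\omega^1$ be solutions on $[s,\infty)$ with $\omega^1(s)-\omega^0(s)=L\xi$. Assume that $\xi$ has norm at most $\ell>0$ for both $g^0(s)$ and $g^1(s)$. Then
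$$
|\omega^1(t)-\omega^0(t)|_{g^0(t)}\leq C_n\Big(\frac{\ell^2}{t-s}\Big)^{1/4},\qquad t\geq s+\ell^2.
$$
\end{proposition}

\begin{proof}
For $u\in[0,1]$, let $\omega^u(t)=\omega^0(s)+L\alpha^u(t)$ be the solution whose potential has initial value $\alpha^u(s)=u\xi$. Matrix inversion is convex, so $|\xi|_{g^u(s)}\leq\ell$. By Proposition \ref{contr}, $\xi^u=\partial_u\alpha^u$ satisfies $|\xi^u(t)|_{g^u(t)}\leq\ell$ for all $t\geq s$.

Fix $t$ and set $\varepsilon=\ell/\sqrt{t-s}\leq1$ and $Q=\max_{u,u'}\tr_{\omega^u}\omega^{u'}$. By \eqref{trL} and Lemma \ref{decay},
$$
\tr_{\omega^u}\omega^{u'}-n=\int_u^{u'}\xi^w(\zeta^u)\,dw\leq C_n\varepsilon\sqrt Q.
$$
It follows that $Q\leq n+C_n\varepsilon$. The eigenvalues $\lambda_1,\dots,\lambda_n$ of $\omega^1(t)$ relative to $\omega^0(t)$ therefore satisfy $\sum(\lambda_i+\lambda_i^{-1}-2)\leq C_n\varepsilon$, whence $|\lambda_i-1|\leq C_n\sqrt\varepsilon$.
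\end{proof}

\begin{proposition}\label{typeIII}
For each $k\geq0$, $|D^k\Rm|+|D^{k+1}H|=O(t^{-1-k/2})$.
\end{proposition}

\begin{proof}
We use the evolution equations of the generalized Ricci flow (see \cite{S1} and \cite[Chapter 5]{GS}). The functions involved are constant on $G$, so their Laplacians vanish and the maximum principle is trivial. For $u=|\Rm|^2+|DH|^2+|H|^4$, these equations give
$$
\tfrac{d}{dt}|H|^2\leq-|DH|^2+C|\Rm||H|^2+C|H|^4,\qquad \tfrac{d}{dt}u\leq Cu^{3/2}.
$$
Every homogeneous metric satisfies $|\Rm|\leq C_n|\Ric|$, by the gap theorem in \cite{BLS}. So \eqref{Sdot} and Lemma \ref{decay} imply that $\int_t^\infty(|\Rm|^2+|H|^4)\leq C/t$, and then $\int_t^\infty u\leq C/t$ by the first inequality above. If $t\geq2$ and $u(t)\geq4/t^2$, the second inequality shows that $u\geq u(t)/C$ on $[t-u(t)^{-1/2},t]\subset[t/2,t]$. Integrating over this interval, we get $u(t)^{1/2}\leq C/t$. This is the case $k=0$, and the others follow from the Shi-type derivative estimates in \cite{S1,GS}.
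\end{proof}

\section{The slow subalgebra}\label{slow}

The function $q(X)=\limsup_{t\to\infty}|X|_t/\sqrt t$ is a $J$-invariant seminorm on $\ggo$. By \eqref{almost} it is finite, and
\begin{equation}\label{q}
\sqrt t\,q(X)\leq C|X|_t,\qquad X\in\ggo,\quad t\geq1.
\end{equation}
Its kernel
$$
\kg=\{X\in\ggo:|X|_t=o(\sqrt t)\}
$$
is the same for all solutions, by Proposition \ref{mono}.

\begin{lemma}\label{k}
\begin{itemize}
\item[(i)] $\kg$ is a $J$-invariant solvable subalgebra. For $X\in\kg$, the eigenvalues of $\ad X$ on $\ggo$ are imaginary, and the image of $X$ in each simple factor of $\ggo/\rg$ is zero or elliptic.
\item[(ii)] If $\kg\subset\ngo$, then $\kg$ is an ideal of $\ggo$ and
\begin{equation}\label{small}
|[X,Y]|_t\leq Ct^{-1/2}|X|_t|Y|_t,\qquad X,Y\in\kg.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We estimate the terms in \eqref{bracket} for the metric $g(t)$ by means of Lemma \ref{decay}. First, $|\nu|_t\leq Ct^{-1/2}$. If $V_k$ is abelian, then $\pi_k(X^{<k})=\pi_k(X)$ does not depend on $t$, and its symmetric part has norm at most $Ct^{-1/2}|X|_t$. By \eqref{sym}, $|\pi_k(X)|_t$ is bounded in time for each $X\in\ggo$. If $X\in\kg$, the symmetric part tends to zero, so $\pi_k(X)$ has imaginary eigenvalues.

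For $Y\in\ngo$, formula \eqref{bracket} reduces to $[X,Y]=\nu(X,Y)+\sum\pi_k(X)Y^k$, where the sum runs over the abelian factors. This proves (ii).

To prove (i), fix $X,Y\in\kg$ and a simple factor $V_k$. Let $p:\ggo\to V_k$ be the homomorphism with $\pi_k=\ad\circ\,p$. Choose at each time a basis as in \eqref{milnor}, with dual basis $\{u^i\}$. We have $a,b\geq t/C$ by \eqref{Rk}, while the metric of $V_k$ is at most $Ct$ times a fixed one. Hence $u^1$ and $u^2$ stay bounded. So does $u^3$, because the Killing form of $V_k$ is $2((u^1)^2+(u^2)^2-(u^3)^2)$. This identity also fixes the determinant of the basis up to sign. The bases therefore stay in a compact set, and $a,b,c\leq Ct$.

Write $pX=W+X^k$, where $W=p(X^{<k})=\sum w_iu_i$ and $X^k=\sum x_iu_i$. Since $X\in\kg$, we have $x_1,x_2=o(1)$ and $x_3=o(\sqrt{t/c})$. Up to sign, the numbers $w_1(b+c)/\sqrt{bc}$ and $w_2(a+c)/\sqrt{ac}$ are entries of $2\Sym\ad W$ in an orthonormal basis. They tend to zero, so $w_1,w_2=o(\sqrt{c/t})$. The fixed vector $pX$ is thus a multiple of every accumulation point of $u_3$, so it is zero or elliptic, and $w_3=O(1)-x_3=O(\sqrt{t/c})$.

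The same holds for $pY=W'+Y^k$. Consequently $[pX,pY]=0$, and all the coordinates of $[W,W']$ tend to zero. It follows that
$$
[X,Y]^k-\nu(X,Y)^k=[pX,pY]-[W,W']
$$
has norm $o(\sqrt t)$. By the first paragraph, so do $\nu(X,Y)$ and the components of $[X,Y]$ in the abelian factors. Hence $[X,Y]\in\kg$. Finally, $\kg$ is solvable because its image in $\ggo/\rg$ is abelian.
\end{proof}

The rotations hidden in $\ad\kg$ are what may prevent $\kg$ from lying in $\ngo$. We now show that they are symmetries of the problem. Let $A_\CC\subset\Aut(\ggo_\CC)$ be the Zariski closure of the group generated by $e^{\ad\kg}$. It is connected, solvable and defined over $\RR$, and its characters have modulus one on $e^{\ad\kg}$ by Lemma \ref{k}. Its group of real points is therefore $A=T\ltimes U$, with $T$ a compact torus and $U$ unipotent. We refer to \cite{Bor} for the facts on algebraic groups used here.

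\begin{lemma}\label{torus}
After a conjugation in $A$, the torus $T$ commutes with $J$, and every left-invariant pluriclosed metric is in the same Aeppli class as its $T$-average.
\end{lemma}

\begin{proof}
Let $B\subset A_\CC$ be the stabilizer of the subalgebra $\ggo^{0,1}$. It acts on the Dolbeault cohomology $H^*(\ggo^{0,1},\Lambda^*(\ggo_\CC/\ggo^{0,1})^*)$ of $(\ggo,J)$. The kernel $B'$ of this action is a normal algebraic subgroup of $B$, and by Cartan's formula its Lie algebra contains $\ad\kg^{0,1}$.

If a character $\chi$ of $A_\CC$ is trivial on $B'$, then $d\chi(\ad X)+i\,d\chi(\ad JX)=0$ for all $X\in\kg$. Both values of $d\chi$ are imaginary, so both vanish and $\chi$ is trivial. Hence $B'$ maps onto $A_\CC/U_\CC$ and contains a maximal torus $T'$ of $A_\CC$. Being normal, $B'$ then contains every torus of $B$.

We claim that $A$ is transitive on the connected manifold
$$
\mathcal O=A_\CC/B=U_\CC/(U_\CC\cap B).
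$$
Since $[\ag_\CC,\ag_\CC]\subset\ad\kg_\CC$, the subspace $\tg'+\ad\kg_\CC$ is a subalgebra. It is the sum of $\tg'$ and an algebra of nilpotent endomorphisms, so it is algebraic and equals $\ag_\CC$. As $\kg_\CC=\kg+\kg^{0,1}$, we get $\ag_\CC=\bg+\ad\kg$, and the $A$-orbit of the base point is open. On the other hand, orbits of connected unipotent groups of real linear maps are closed \cite[Theorem 3.1.4]{CG}. Applied to left and right multiplication of matrices, this shows that $U\cdot(U_\CC\cap B)$ is closed. So the $U$-orbit of the base point is closed, and so is its $A$-orbit, as $T$ is compact. The claim follows.

The torus $T_\CC$ is conjugate to $T'$, so it fixes a point of $\mathcal O$. By the claim, we can assume that $T\subset B$. Then $T$ commutes with $J$, and $T\subset B'$. The forms with zero $T$-average thus make up a double complex which is exact for $\db$ and, by conjugation, for $\partial$.

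Let $\psi$ be the difference between a pluriclosed metric and its average, and work in this complex. Since $\db\partial\psi=0$, there is a $(2,0)$-form $\beta$ with $\partial\psi=\db\beta$. The $(3,0)$-form $\partial\beta$ is $\db$-closed, hence zero, so $\beta=\partial\gamma$ with $\gamma$ of type $(1,0)$. Now $\partial(\psi+\db\gamma)=0$, so $\psi+\db\gamma=\partial\gamma'$ with $\gamma'$ of type $(0,1)$. Taking real parts, we obtain $\psi=L\operatorname{Re}(\gamma'-\gamma)$.
\end{proof}

The torus allows us to change the group, in the manner of the modifications of Gordon and Wilson \cite{GW}.

\begin{proposition}\label{reduction}
There is a simply transitive Lie group $G'$ of biholomorphisms of $(G,J)$, solvable if $G$ is, with the following properties.
\begin{itemize}
\item[(i)] For every $G$-invariant solution $\omega(t)$ there is a $G'$-invariant solution $\hat\omega(t)$ with $|\omega(t)-\hat\omega(t)|_t\leq Ct^{-1/4}$ on the whole manifold.
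\item[(ii)] Under the identifications $\ggo'=T_eG=\ggo$, the subspace $\kg$ is the slow subalgebra of $\ggo'$ and lies in its nilradical.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\hat\omega(t)$ be the solution starting at the $T$-average of $\omega(1)$. It is invariant under $T\ltimes G$, and it satisfies the estimate in (i) by Lemma \ref{torus} and Proposition \ref{stab}. If a subalgebra $\ggo'\subset\tg\ltimes\ggo$ is complementary to $\tg$, then the corresponding connected subgroup $G'$ has an open orbit on $G$. It acts by isometries, so it is transitive, and simply transitive because $G$ is simply connected. In particular $G'$ is diffeomorphic to $\RR^{2n}$, and $\hat\omega(t)$ is a left-invariant solution on $G'$ with slow subalgebra $\kg$.

Suppose first that $\kg\not\subset\rg$. By Lemma \ref{k}, the action of $A$ on some simple factor $V_k$ is not unipotent, so some $\delta\in\tg$ acts on $V_k$ as a nonzero elliptic element. The action on $V_k$ defines a homomorphism of $\RR\delta\ltimes\ggo$ onto $\mathfrak{sl}_2(\RR)$. Let $\ggo'$ be the preimage of the upper triangular subalgebra. It is complementary to $\tg$, and its Levi factor has one simple ideal less than that of $\ggo$. After finitely many such steps, we can assume that $\kg\subset\rg$.

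In that case $[\kg,\ggo]\subset\ngo$, so $A$ acts trivially on $\ggo/\ngo$. For $X\in\kg$, let $\phi(X)$ be the $\tg$-component of $\ad X\in\ag=\tg\oplus\mathfrak u$. It vanishes on $\kg\cap(\ngo+[\ggo,\ggo])=\kg\cap\ngo$, so it extends to a linear map $\phi:\ggo\to\tg$ vanishing on $\ngo+[\ggo,\ggo]$. The subspace $\ggo'=\{X-\phi(X):X\in\ggo\}$ is complementary to $\tg$, and it is an ideal because it contains the derived algebra of $\tg\ltimes\ggo$. If $X\in\kg$, then $X-\phi(X)$ lies in the radical of $\ggo'$, and its adjoint map takes values in $\ngo$ and is nilpotent on $\ngo$. It therefore lies in the nilradical of $\ggo'$.

The choices that define $G'$ do not involve the solution.
\end{proof}

\section{Convergence}\label{conv}

Assume that $(G,J)$ admits a left-invariant pluriclosed metric, and fix $G'$ as in Proposition \ref{reduction}, with $G'=G$ if $\kg\subset\ngo$. Let $\mu$ be the Lie bracket of $\ggo'$, viewed on the vector space $\ggo$. By Lemma \ref{k}, $\kg$ is a $J$-invariant nilpotent ideal for $\mu$, and it inherits a pluriclosed metric. A nilpotent Lie algebra with a pluriclosed structure has $J$-invariant center \cite{EFV1} and is at most $2$-step nilpotent \cite{AN}. If $\zg$ is the center of $(\kg,\mu)$, we can therefore choose $J$-invariant subspaces with
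$$
\ggo=\ggo_0\oplus\ggo_1\oplus\ggo_2,\qquad\kg=\ggo_1\oplus\ggo_2,\qquad\zg=\ggo_2,
$$
and then $\mu(\ggo_i,\ggo_j)\subset\bigoplus_{l\geq i+j}\ggo_l$. For $t>0$ we define
$$
h_t|_{\ggo_j}=t^{j/4}I,\qquad\mu_t=h_t^{-1}\mu(h_t\cdot,h_t\cdot).
$$
As $t\to\infty$, $\mu_t$ converges to the associated graded Lie bracket $\mu_\infty$, for which $J$ is integrable and each $h_t$ is an automorphism. The simply connected group of $\mu_\infty$ is $G_\infty=(G'/K)\ltimes K$, where $K\subset G'$ is the normal subgroup with Lie algebra $\kg$. It is again diffeomorphic to $\RR^{2n}$.

\begin{theorem}\label{main}
Let $G$ be a Lie group diffeomorphic to $\RR^{2n}$ with a left-invariant complex structure $J$, and let $\omega(t)$ be a left-invariant PCF-solution. Then $\omega(t)$ is immortal, $|\Rm|+|H|^2\leq C/t$, and the following hold as $t\to\infty$.
\begin{itemize}
\item[(i)] $t^{-1}h_t^*\omega(t)$ converges to a hermitian metric $\omega_\infty$ on $(\ggo,J)$, which depends only on the Aeppli class of $\omega(1)$.
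\item[(ii)] $(G_\infty,J,\omega_\infty)$ is an expanding soliton, with solution $t\,(h_t^{-1})^*\omega_\infty$.
\item[(iii)] $(G,J,\omega(t)/t)$ converges in the pointed sense to $(G_\infty,J,\omega_\infty)$.
\end{itemize}
If $\kg\subset\ngo$, then $\omega_\infty$ depends only on the restriction of $\omega(1)$ to $\zg$.
\end{theorem}

\begin{proof}
Long-time existence and the curvature bound were proved in Section \ref{flow}. Until the last step we assume that $\kg\subset\ngo$, so that $G'=G$. Norms without a subscript refer to $g(1)$, and $X_j$ is the $\ggo_j$-component of $X$.

\smallskip\noindent{\it Step 1: growth rates.} We claim that
\begin{equation}\label{rates}
C^{-1}g(1)\leq t^{-1}h_t^*g(t)\leq Cg(1),\qquad\big|\alpha(t)|_{\ggo_j}\big|\leq Ct^{1-j/4}.
\end{equation}
For $X\in\kg$, the map $J\ad X$ sends $\ggo$ to $\kg$, $\kg$ to $\zg$ and $\zg$ to $0$, and so does $\ad JX$. Hence $\kappa|_\kg=0$, and \eqref{ode} and Lemma \ref{decay} give
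\begin{equation}\label{alphak}
|\alpha(t)(X)|\leq C\int_1^tr^{-1/2}|X|_r\,dr,\qquad X\in\kg.
\end{equation}
We also have $|X|_t^2=|X|^2-\alpha(t)([X,JX])$. Thus $g(t)$ is constant on $\zg$, and $\alpha(t)|_\zg=O(\sqrt t)$ by \eqref{alphak}. Since $[\kg,\kg]\subset\zg$, it follows that $g(t)|_\kg=O(\sqrt t)$, and then that $\alpha(t)|_\kg=O(t^{3/4})$. Finally, $g(t)=O(t)$ by \eqref{almost}, and so $\alpha(t)=O(t)$ by \eqref{ode}. This proves all the upper bounds.

For the lower bound, let $X\in\ggo$. As $q$ induces a norm on $\ggo/\kg$, we get $\sqrt t\,|X_0|\leq C|X|_t$ from \eqref{q}. Therefore $|X_1+X_2|_t\leq C|X|_t$. For $Y\in\kg$, the vector $[X_1,Y]$ lies in $\zg$, so \eqref{small} gives
$$
|[X_1,Y]|=|[X_1+X_2,Y]|_t\leq Ct^{-1/2}|X|_t\,t^{1/4}|Y|.
$$
The map $X_1\mapsto\ad X_1|_\kg$ is injective on $\ggo_1$, hence $t^{1/4}|X_1|\leq C|X|_t$. It follows that $|X_2|=|X_2|_t\leq C|X|_t$, which completes the proof of \eqref{rates}.

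\smallskip\noindent{\it Step 2: limit solutions.} For $\lambda\geq1$, the family
$$
\omega_\lambda(t)=\lambda^{-1}h_\lambda^*\omega(\lambda t),\qquad t\geq1/\lambda,
$$
is a PCF-solution for the bracket $\mu_\lambda$. It can be written as
$$
\omega_\lambda(t)=\lambda^{-1}h_\lambda^*\omega(1)+L_{\mu_\lambda}\alpha_\lambda(t),\qquad\alpha_\lambda(t)=\lambda^{-1}h_\lambda^*\alpha(\lambda t).
$$
As $\lambda\to\infty$, the first summand tends to the form $\eta(X,Y)=\omega(1)(X_2,Y_2)$. Put $m_t=t\,(h_t^{-1})^*g(1)$. Then \eqref{rates} says that $g_\lambda(t)$ is uniformly equivalent to $m_t$ and that $|\alpha_\lambda(t)|_{m_t}\leq C\sqrt t$. By continuous dependence for ODEs, any sequence $\lambda_i\to\infty$ has a subsequence along which $\omega_{\lambda_i}(t)$ converges to a PCF-solution $\widetilde\omega(t)$, $t>0$, on $(G_\infty,J)$. For every $t>0$ it satisfies
\begin{equation}\label{class}
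C^{-1}m_t\leq\widetilde g(t)\leq Cm_t,\qquad\widetilde\omega(t)\in\eta+\big\{L_{\mu_\infty}\xi:|\xi|_{m_t}\leq C\sqrt t\big\}.
\end{equation}

\smallskip\noindent{\it Step 3: uniqueness.} There is only one solution on $(G_\infty,J)$ which satisfies \eqref{class} for some $C$. Indeed, Proposition \ref{stab} applies to any two of them, at any initial time $s>0$, with $\ell=C\sqrt s$. Fixing $t$ and letting $s\to0$, we see that they coincide.

Hence $\lambda^{-1}h_\lambda^*\omega(\lambda)=\omega_\lambda(1)$ converges to $\omega_\infty:=\widetilde\omega(1)$, which depends only on $\eta$. Since $h_\lambda$ is an automorphism of $\mu_\infty$ and $h_\lambda^*\eta=\lambda\eta$, the solution $\lambda^{-1}h_\lambda^*\widetilde\omega(\lambda t)$ also satisfies \eqref{class}, for every $\lambda>0$. It must equal $\widetilde\omega(t)$, and for $t=1$ this says that $\widetilde\omega(\lambda)=\lambda(h_\lambda^{-1})^*\omega_\infty$. Parts (i) and (ii) and the last assertion follow, because forms in $L\ggo^*$ vanish on $\zg$.

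\smallskip\noindent{\it Step 4: pointed convergence.} The subgroup $K$ is closed, simply connected and nilpotent. The bundle $G\to S:=G/K$ therefore has a smooth section $\sigma$ with $\sigma(e)=e$, and
$$
\Phi_t:\kg\times S\longrightarrow G,\qquad\Phi_t(Y,x)=\exp(h_tY)\,\sigma(x),
$$
is a diffeomorphism. Let $\vartheta_G,\vartheta_K,\vartheta_S$ be the left Maurer-Cartan forms. We identify $K$ with $\kg$ by the exponential map and $\ggo/\kg$ with $\ggo_0$. As $h_t|_\kg$ is an automorphism of $\kg$,
$$
h_t^{-1}\Phi_t^*\vartheta_G=h_t^{-1}\Ad(\sigma(x))^{-1}h_t\,\vartheta_K+h_t^{-1}\sigma^*\vartheta_G.
$$
This converges smoothly on compact sets to $x^{-1}\cdot\vartheta_K+\vartheta_S$, where $S$ acts on $\kg$ through its actions on $\kg/\zg$ and $\zg$. The limit is the Maurer-Cartan form of $G_\infty$. In view of (i), $\Phi_t^*J$ and $\Phi_t^*\omega(t)/t$ converge smoothly on compact sets to the left-invariant tensors $J$ and $\omega_\infty$ on $G_\infty$.

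\smallskip\noindent{\it Step 5: the general case.} We apply the above to the $G'$-invariant solution $\hat\omega(t)$ of Proposition \ref{reduction}. Since $|\omega(t)-\hat\omega(t)|_t\to0$, the forms $t^{-1}h_t^*\omega(t)$ and $t^{-1}h_t^*\hat\omega(t)$ have the same limit. By Proposition \ref{stab}, it depends only on the Aeppli class of $\omega(1)$. This gives (i) and (ii). Moreover, $\Phi_t^*J\to J$ and $\Phi_t^*\omega(t)/t\to\omega_\infty$ uniformly on compact sets.

It remains to upgrade this to smooth pointed convergence. By Proposition \ref{typeIII} and $\nabla^+J=0$, the curvature of $g(t)/t$ and the tensor $J$ are uniformly bounded, together with each of their covariant derivatives. The uniform convergence bounds the volume of unit balls from below, and hence also the injectivity radius. By the Cheeger-Gromov compactness theorem, any sequence $t_i\to\infty$ has a subsequence along which $(G,J,\omega(t_i)/t_i)$ converges smoothly to a complete pointed hermitian manifold $M$, through embeddings $\Psi_i$. On compact sets, the maps $\Psi_i^{-1}\Phi_{t_i}$ have bi-Lipschitz constants tending to $1$, and their differentials commute with the complex structures up to an error tending to zero. They subconverge to an isometry $G_\infty\to M$. This isometry is smooth by the Myers-Steenrod theorem, and it is holomorphic because the differentials converge weakly. Every subsequential limit is thus $(G_\infty,J,\omega_\infty)$, and (iii) follows.
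\end{proof}

\begin{remark}
By (ii), $\omega_\infty$ is a fixed point of the flow only if $\ggo=\ggo_2$. This happens precisely when $(G,J)$ carries a left-invariant flat K\"ahler metric. Indeed, if $\ggo=\ggo_2$, then $\omega(t)$ itself converges by (i), and its limit has $\Rm=0$ and $H=0$. Conversely, a flat K\"ahler metric $\omega_f$ has $\zeta=0$ by Lemma \ref{decay}, so $\tr_{\omega_f}\omega(t)$ is constant and $\omega(t)$ is bounded.
\end{remark}

\section{Solvable Lie groups and examples}\label{solv}

Theorem \ref{main} restricts the groups which carry pluriclosed metrics. Recall that a simply connected solvable Lie group is {\it exponential} if no $\ad X$ has a nonzero imaginary eigenvalue. In that case $\kg\subset\ngo$ by Lemma \ref{k}, so $G'=G$.

\begin{corollary}\label{structure}
Let $(G,J)$ be a simply connected solvable Lie group admitting a left-invariant pluriclosed metric. Then $\ggo'$ has a $J$-invariant ideal $\kg$, at most $2$-step nilpotent, such that the complex structure of $\ggo'/\kg$ is tamed by an exact symplectic form. If all the eigenvalues of all the maps $\ad X$, $X\in\ggo$, are imaginary, then $G'$ is at most $2$-step nilpotent and $G$ is at most $3$-step solvable.
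\end{corollary}

\begin{proof}
For the bracket $\mu_\infty$, the subspace $\ggo_0$ is a subalgebra isomorphic to $\ggo'/\kg$. By \eqref{class}, $\omega_\infty|_{\ggo_0}$ is the $(1,1)$-part of an exact form, which therefore tames $J$. If the eigenvalues are imaginary for $\ggo$, then they are also imaginary for $\tg\ltimes\ggo$ and for $\ggo'/\kg$. The latter is then unimodular and has no exact volume form unless it is zero. So $\ggo'=\kg$, and we conclude by noting that $[\ggo,\ggo]\subset\ggo'$.
\end{proof}

\begin{corollary}\label{solitons}
Let $(G,J)$ be an exponential Lie group admitting a left-invariant pluriclosed metric. It admits an expanding soliton if and only if $(\ggo,\lb,J)$ is isomorphic to $(\ggo,\mu_\infty,J)$. Two expanding solitons which agree on $\zg$ differ by a holomorphic automorphism of $G$.
\end{corollary}

\begin{proof}
The condition is sufficient by Theorem \ref{main}, (ii). Conversely, if $\omega(t)=t\varphi_t^*\omega$, then $\varphi_th_t$ is an isomorphism from $(\mu_t,J,t^{-1}h_t^*\omega(t))$ to $(\lb,J,\omega)$. These maps stay in a compact subset of $\mathrm{GL}(\ggo)$ by \eqref{rates}, so $(\lb,J,\omega)$ is isomorphic to $(\mu_\infty,J,\omega_\infty)$. The last claim holds because $\omega_\infty$ is determined by $\omega|_\zg$.
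\end{proof}

In the examples below, $Je_{2i-1}=e_{2i}$ and $e^{ij}=e^i\wedge e^j$.

\begin{example}
The three growth rates can occur together. Let $\ggo$ be the $6$-dimensional Lie algebra with nonzero brackets
\begin{gather*}
[e_2,e_1]=e_1,\qquad[e_2,e_3]=-\unm e_3,\qquad[e_2,e_4]=\unm e_4,\\
[e_1,e_3]=e_4,\qquad[e_4,e_3]=e_5.
\end{gather*}
We have $de^1=e^{12}$ and $de^5=e^{34}$, and the metrics $\omega=xe^{12}+ye^{34}+e^{56}$ are pluriclosed. Here $\zeta^\flat=e^1+y^{-1}e^5$ and $d\kappa=-\unm e^{12}$, so the flow is $\dot x=3/2$, $\dot y=1/y$. Therefore $\ggo_j=\la e_{2j+1},e_{2j+2}\ra$ and $\omega_\infty=\tfrac32e^{12}+\sqrt2\,e^{34}+e^{56}$.
\end{example}

\begin{example}
The slow subalgebra is not always an ideal. Let $\ggo=\mathfrak{sl}_2(\RR)\oplus\RR e_4$, with $e_1,e_2,e_3$ as in \eqref{milnor}. For $\omega=xe^{12}+ye^{34}$ the flow is $\dot x=1+y/x$, $\dot y=0$, so $\kg=\la e_3,e_4\ra$. The torus $T$ is generated by $\ad e_3$, and Proposition \ref{reduction} replaces $G$ by a solvable group. The limit is the product $\RR H^2\times\CC$, in agreement with \cite{Bol}.
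\end{example}

\end{document}
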